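\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theo}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oo}{\mathscr O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\wt}{\operatorname{wt}}

\title{\textbf{Flat compactifications of the universal moduli space of principal bundles over curves with simple singularities}}
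\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the moduli spaces of semistable symplectic sheaves, and those of semistable torsion-free sheaves of any rank, form flat projective families over the stack of all curves with ADE singularities and ample dualizing sheaf. In the symplectic case every fiber is a klt Fano variety. We also construct flat projective compactifications for $\SL_n$ over the same stack, and for $\SO_n$ and $\Spin_n$ over the curves whose singularities have Coxeter number at most $45$ and $7$ respectively.
\end{abstract}

\noindent\textsl{Keywords:} principal bundles, universal moduli, simple singularities, flatness.\\
\textsl{MSC:} 14H60; 14D20.

\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group and $X$ a smooth projective curve of genus $g\ge2$. Semistable principal $G$-bundles on $X$ have a projective moduli space $\mathrm M_X(G)$, due to Ramanathan \cite{Ram}. For $G=\GL_n$, where we always fix the degree, Pandharipande \cite{Pan} extended the family of these spaces over $\overline{\mathrm M}_g$. For semisimple $G$, Mu\~noz Casta\~neda \cite{MC} did so by means of singular principal bundles. He left open whether the bundles on smooth curves are dense in his space, and he did not consider flatness. As Wilson \cite{Wil} points out, one would like a compactification that is flat and projective, solves a moduli problem, and has this density property.

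The same can be asked over the other modular compactifications of $\mathrm M_g$, which contain curves with cusps, tacnodes and worse singularities \cite{AFS}. The problem is then of a different nature. A node has a one-dimensional deformation space, over which flatness just means absence of torsion. A simple singularity with Milnor number $\mu$ has a deformation space of dimension $\mu$, and flatness becomes a question about depth and fiber dimension.

We treat this problem for the classical groups. Let $\cU_g$ be the smooth stack of connected reduced projective curves of genus $g$ with ample dualizing sheaf and simple (ADE) singularities. Let $\cU_g^{\le h}$ be the open substack where all the singularities have Coxeter number at most $h$. Our main result is as follows.

\begin{theo}[Theorems \ref{exist}, \ref{fibers} and \ref{modular}]
Let $g\geq2$. Put $\cU=\cU_g$ if $G$ is $\GL_n$, $\SL_n$ or $\Sp_n$ ($n$ even). For $n\ge3$, put $\cU=\cU_g^{\le45}$ if $G=\SO_n$, and $\cU=\cU_g^{\le7}$ if $G=\Spin_n$. There is a flat projective morphism
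$$\pi:\mathrm M_G\longrightarrow\cU$$
whose fiber over a smooth curve $X$ is $\mathrm M_X(G)$. In particular, the locus over smooth curves is dense. Moreover:
\begin{enumerate}
\item[(a)] For $\GL_n$ and $\Sp_n$, $\mathrm M_G$ is the moduli space of all semistable torsion-free, respectively symplectic, sheaves of uniform rank $n$, with its natural scheme structure.
\item[(b)] For $G\neq\GL_n$, all the fibers are Cohen--Macaulay.
\item[(c)] For $\SL_n$ and $\Sp_n$, the fiber over any $X$ is the normal variety $\operatorname{Proj}\bigoplus_k H^0(\Bun_G(X),\theta^k)$, where $\theta$ is the theta line bundle, and the summands have the Verlinde dimensions. For $\Sp_n$ it is a klt Fano variety.
\end{enumerate}
\end{theo}

Symplectic sheaves are singular principal bundles for the standard representation, so (a) concerns the moduli problem of \cite{MC} itself. The bound $45$ allows $A_{\le44}$, $D_{\le23}$, $E_6$, $E_7$ and $E_8$, and the bound $7$ allows $A_{\le6}$ and $D_4$. Thus, for each of these groups, the theorem covers stable curves, pseudostable curves and all the models of \cite{AFS}. Taking invariants gives a projective scheme over each model, with reduced fibers $(\pi^{-1}(X)/\!\!/\mathrm{Aut}X)_{\rm red}$.

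The proof rests on a statement about singularities. Let $\cZ_G$ be the normalized closure, in the stack of singular principal bundles, of the locus of bundles on smooth curves.

\begin{theo}[Theorem \ref{klt}]
For $G=\SL_n$, $\Sp_n$ and $\SO_n$, the stack $\cZ_G$ over $\cU$ is klt.
\end{theo}

\subsection{Strategy and earlier work}

\subsubsection{The steps of the proof}
\begin{enumerate}
\item A simple singularity has finitely many indecomposable torsion-free modules, and they are gradable. So a non-klt point of $\cZ_G$ would produce one that is fixed by $\Gm$, at which a transversal slice has canonical bundle of non-positive weight.
\item Riemann--Roch expresses this weight through Hilbert series, and Auslander--Reiten theory shows that it is positive.
\item Hence $\cZ_G$ is Cohen--Macaulay, and a dimension count shows that it is flat. The GIT construction for swamps gives $\mathrm M_G$, and a vanishing theorem gives (c).
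\item By skew Howe duality, the degree $r$ part of the homogeneous coordinate ring of the scheme of framed sheaves is a sum of spaces of coinvariants for $\SL_r$ or $\Sp_{2r}$. So (c), for all $r$, implies (a).
\end{enumerate}
Step 1 is a variant of the Flenner--Watanabe criterion for rationality of a graded singularity. Step 2 uses the familiar computation of graded morphisms from an Auslander--Reiten quiver, as in \cite{KST}. Step 4 uses the free fermion construction behind rank-level duality \cite{Has}.

\subsubsection{Earlier work}
On nodal curves, Faltings \cite{Fal} found the local structure of symplectic and orthogonal sheaves, Mu\~noz Casta\~neda and Schmitt \cite{MS} described the space of \cite{MC} for large stability parameter, and Balaji \cite{Bal} constructed flat one-parameter degenerations. The closest results are the flat families over $\overline{\mathcal M}_g$ obtained from conformal blocks by Belkale and Gibney for $\SL_n$ \cite{BG}, by Wilson in types A and C \cite{Wil}, and by Zhang and Zhou for simply connected classical groups \cite{ZZ}. All of these concern nodal curves.

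Beyond nodes, the rank one case is classical \cite{AIK}. Projective moduli spaces were constructed by Langer \cite{Lan} for singular principal bundles on integral curves, and by Grimes \cite{Gri} for sheaves on pseudostable curves. Belkale and Fakhruddin \cite{BF} suggested studying conformal blocks over the other compactifications of $\mathrm M_g$. A related algebraic problem, the comparison of Zhu's algebra with the $C_2$-algebra, is studied in \cite{GG,FL}.

\subsection{Outline}

Section \ref{numerical} contains the numerical estimates. Section \ref{stack} proves that $\cZ_G$ is klt and flat. Section \ref{main} constructs $\mathrm M_G$ and proves (a)--(c). We work over $\C$, and curves are connected, reduced and projective, with simple singularities.

\section{Numerical results on simple curve singularities}\label{numerical}

\subsection{Preliminaries}

Let $R=\C[x,y]/(f)$ be a simple singularity, with Milnor number $\mu$, Coxeter number $h$, normalization $\widetilde R$, and $\delta_R=\dim\widetilde R/R$. We grade it so that $\deg f=2h$. The degrees of $x$ and $y$ are then at most $h$, and their sum is $h+2$.

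A module means a finitely generated torsion-free module over the completion of $R$, or a graded one over $R$. Rational degrees are allowed. We write $M^\vee$ for the dual, $\Omega M$ for the syzygy, $\sHom$ for morphisms modulo those that factor through a free module, and $b(M)$ for the number of generators of the non-free part of $M$. A module has \emph{uniform rank} if its rank is the same on all branches.

We use the following facts from \cite{Kno} and \cite[Chapters 9, 10, 12, 15]{Yos}. The set $I$ of non-free indecomposable modules is finite, and its members are gradable. The Auslander--Reiten (AR) translate of $N\in I$ is $(\Omega N)(h-2)$, and $\Omega^2N=N(-2h)$. The AR quiver on $I$ has no multiple arrows. If we identify $N$ with $\Omega N$, and each arrow $M\to N$ with the arrow $\Omega N\to M$, we obtain a tree, with one loop attached in type $A_{\rm even}$.

Let $\Sigma$ be the Kleinian singularity $f+\zeta^2=0$, and $M^\sharp$ the syzygy of $M$ over $\Sigma$. The non-free indecomposable reflexive modules $M_i$ on $\Sigma$ correspond to the fundamental weights $\omega_i$, and $\Omega M_i\simeq M_i^\vee\simeq M_{i^*}$. If the non-free part of $M^\sharp$ is $\bigoplus M_i^{m_i}$, we put
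$$w(M)=\sum m_i\omega_i .$$
Roots have square length $2$. We have $w(M^\vee)=w(M)$ and $b(M)=\langle w(M),\tilde\alpha\rangle$, where $\tilde\alpha$ is the highest root. For $N\in I$, the weight $w(N)$ is $\omega_i$ with $i=i^*$ if $N\not\simeq\Omega N$, and $\omega_i+\omega_{i^*}$ with $i\ne i^*$ otherwise. It determines the pair $\{N,\Omega N\}$. In particular $N^\vee$ is $N$ or $\Omega N$.

\begin{lemma}\label{mckay}
If $F$ has uniform rank, then $w(F)$ lies in the root lattice, and $\dim\sHom(F,M)=\langle w(F),w(M)\rangle$ for every $M$.
\end{lemma}
\begin{proof}
The class group of $\Sigma$ is the weight lattice modulo the root lattice. Up to sign, the class of $F^\sharp$ is that of the cycle of $F$, which is a multiple of $\operatorname{div}\zeta$. This gives the first claim.

Through Tate cohomology, $\dim\sHom(F,M)-\dim\sHom(F,\Omega M)$ extends to an additive function of an arbitrary finitely generated $F$. It vanishes on $R$ and on the residue field, hence on modules of uniform rank. By \cite{Kno}, the sum of the two dimensions is $\dim\sHom(F^\sharp,M^\sharp)$. Applying $\sHom(M_i,-)$ to the AR triangles of $\Sigma$ gives $\dim\sHom(M_i,M_j)=\langle\omega_i,\omega_j+\omega_{j^*}\rangle$. So the sum is $2\langle w(F),w(M)\rangle$.
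\end{proof}

For $F$ of uniform rank we put $e(F)=\frac12|w(F)|^2=\frac12\dim\sHom(F,F)$. This is a positive integer unless $F$ is free.

\subsection{Gradings and duality}

We now fix the gradings. Choose them first so that the translate of each $N\in I$ is $N'(-2)$ with $N'\in I$. The degrees of an arrow $M\to N$ and of the arrow $N'\to M$ then add up to $2$. Shifting the pairs $\{N,N'\}$ along the tree, we make all arrows have degree $1$. The AR sequences become
\begin{equation}\label{AR}
0\to N'(-2)\to E_N\to N\to0,\qquad E_N=\bigoplus_{M\to N}M(-1)\oplus(\text{free}).
\end{equation}
These conditions determine the gradings up to a common shift, and they are preserved by duality. We choose the shift for which $I$ is closed under graded duality.

\begin{lemma}\label{selfdual}
In types $D$ and $E$, a module $N\in I$ with $N\ne N'$ is self-dual exactly when its vertex is at even distance from the extending vertex of the affine diagram. In all types, every self-dual $N\in I$ has a non-degenerate symmetric form.
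\end{lemma}
\begin{proof}
In types $D$ and $E$ the maximal ideal $\mathfrak m$ sits next to the extending vertex. It is presented by a $2\times2$ matrix of determinant $f$, so $\mathfrak m^\vee\simeq\Omega\mathfrak m\not\simeq\mathfrak m$. If $M\to N$ is an arrow with $M\neq M'$ and $N\ne N'$, there is no arrow $N\to M$ or $N'\to M'$. Since duality reverses arrows, exactly one of $M,N$ is self-dual. This proves the first claim.

Suppose that $N^\vee=N'\neq N$. Then (\ref{AR}) is isomorphic to its dual. As $\End N$ is local, the symmetric or the antisymmetric part of this isomorphism is again one. So $E_N$ has a non-degenerate symmetric or alternating form. Its non-free summands are self-dual and pairwise distinct, so they all inherit forms of that sign.

A self-dual $M\in I$ has a non-degenerate form of exactly one sign. If it is alternating, $M$ has an alternating minimal presentation matrix over $\C[x,y]$ (symmetrize a self-duality of the resolution, as in \cite[Theorem B]{Bea}). So $b(M)$ is even, and it is at least $4$ because $M$ is indecomposable. By the first claim, only two cases remain, both with $b(M)=4$.

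In type $E_8$, $M$ occurs in some $E_N$ as above together with a module with five generators, so its form is symmetric. In type $E_6$ there is an irreducible map $j:\widetilde R\to M$. If $j^\vee j=0$, then $j$ factors through the first term of the AR sequence ending in $\widetilde R$. This forces $\widetilde R\simeq\Omega\widetilde R$, which is false. So the form of $M$ restricts to a non-zero form on a module of rank one, and is therefore symmetric.
\end{proof}

\subsection{Hilbert series}

We write Hilbert series $H_M$ in the variable $z=e^{-u}$, expand them at $u=0$, and put $P_M=H_M/H_R$. Local duality gives $P_{M^\vee}(u)=P_M(-u)$. Let $\mathrm{Tr}_M$ be the graded trace of transposition on $\Hom(M,M^\vee)$, and define
$$\eta(M,N)=H_{\Hom(M,N)}-H_RP_{M^\vee}P_N,\qquad \kappa(M)=\mathrm{Tr}_M-H_R(u)P_M(-2u).$$
Both are additive on direct sums and vanish on free modules.

\begin{theorem}\label{series}
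Let $F$ be a sum of members of $I$ and a graded free module. Assume that it has uniform rank.
\begin{enumerate}
\item $\eta(F,F)=e(F)+\eta_1u+O(u^2)$ with $\eta_1\ge e(F)$.
\item The coefficient of $u$ in $\kappa(F)$ is $\kappa_1=\langle w(F),\xi\rangle$. Here $\xi$ is a dominant rational weight depending only on $R$, and $|\xi|^2$ has the following upper bounds:
$$\begin{array}{ccccc}A_{h-1}&D_m&E_6&E_7&E_8\\ \hline h(h+1)(h+2)/12&m(m^2+2)/3&100&238&688.\end{array}$$
\end{enumerate}
\end{theorem}
\begin{proof}
1) The dual of $E=\End F$ is the image of $F\otimes F^\vee$ in $E$. So $2e(F)$ is the value at $0$ of $H_R(u)(P_E(u)-P_E(-u))$. The function $P_FP_{F^\vee}$ is even and agrees with $P_E$ at $0$. Hence $\eta(F,F)$ is regular at $0$, with value $e(F)$.

Let $A$ be the adjacency matrix of the quiver on $I$, and $T$ the matrix of $N\mapsto N'$. Then $A^t=TA=AT$. Applying $\Hom(M,-)$ to (\ref{AR}) shows that the matrix $(\eta(M,N))$ is the inverse of $1+z^2T-zA$. Split the multiplicity vector of $F$ as $v_++v_-$ with $Tv_\pm=\pm v_\pm$. Then
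$$e^{-u}\eta(F,F)=v_+^t(2\cosh u-A)^{-1}v_++v_-^t(2\sinh u-A)^{-1}v_-.$$
The first term is even in $u$. Since $A$ is skew-symmetric on the $(-1)$-eigenspace of $T$, the second term is odd and equals $2\sinh u\,\|(2\sinh u-A)^{-1}v_-\|^2$. This is non-negative for $u>0$, so $\eta_1-e(F)\geq0$.

Modules with $T$-invariant multiplicities have uniform rank. So we also see that $2-A$ is invertible on $T$-invariant vectors, and that for such vectors
\begin{equation}\label{form}
v^t(2-A)^{-1}v'=\tfrac12\langle w(v),w(v')\rangle .
\end{equation}

2) Let $C$ be the complex (\ref{AR}). We compute the supertrace of transposition on $\Hom^\bullet(C,C^\vee)$, first on its terms and then on its cohomology. As $C^\vee$ is the AR sequence ending in $N'^\vee(2)$, the cohomology has one basis vector for each summand of $N'(-2)$, $E_N$ or $N$ isomorphic to $N'^\vee$ up to shift. These vectors have degrees $-4$, $-3$ and $-2$ respectively. After multiplying by $z^2$ we get
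$$z^2\kappa(N)+z^{-2}\kappa(N')-\sum_{M\to N}\kappa(M)=\epsilon_2(N)z^{-2}+\epsilon_1(N)z^{-1}+\epsilon_0(N),$$
with $\epsilon_i(N)\in\{0,\pm1\}$.

By Lemma \ref{selfdual}, $\epsilon_2(N)$ is $1$ if $N$ is self-dual and $0$ otherwise. The number $\epsilon_1(N)$ vanishes except at the loop in type $A_{\rm even}$. The number $\epsilon_0(N)$ vanishes unless $N^\vee=N'$, and it is then minus the sign of the form on $E_N$. For $N\ne N'$ that form is symmetric, by the lemma and its proof. Hence the right-hand side is $T$-invariant, and the row vector $(\kappa(N))$ equals
$$(e^{2u}\epsilon_2+e^u\epsilon_1+\epsilon_0)(2\cosh2u-A)^{-1}.$$
By (\ref{form}), $\kappa_1=\langle w(F),\xi\rangle$ with $\xi=\sum_N(\epsilon_2(N)+\frac12\epsilon_1(N))w(N)$. This weight is dominant.

Fundamental weights have positive scalar products, so in type $A$ we may replace $\epsilon_1$ by $|\epsilon_1|$. The non-zero coordinates of $\xi$ are then $\pm(h/2-j)$ for $0\le j\le h/2-1$. In types $D$ and $E$, Lemma \ref{selfdual} gives, in Bourbaki's numbering,
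\begin{gather*}
D_m:\ \xi=(m,m-2,m-2,m-4,m-4,\dots),\ \text{ending in }2,2,0\text{ or }1,0;\\
E_6:\ \xi=\omega_1+\omega_3+2\omega_4+\omega_5+\omega_6;\qquad E_7,E_8:\ \xi=2(\omega_2+\omega_3+\omega_5+\omega_7).
\end{gather*}
The table follows.
\end{proof}

\subsection{Determinants}

Let $F$ have uniform rank $n$, and let $Q(R)$ be the total ring of fractions. Call a lattice $L\subset\Lambda^nF\otimes Q(R)$ \emph{admissible} if it contains the image of $\Lambda^nF$, its dual contains the image of $\Lambda^nF^\vee$, and $\dim L/\Lambda^nF_0=\dim F/F_0$ for the free submodules $F_0\subset F$ of rank $n$. This notion is preserved by duality.

\begin{proposition}\label{lattices}
The admissible lattices form a family of dimension at most $\delta_R$. If $b(F)\ge4$, the free admissible lattices form a family of dimension at most $e(F)-2$.
\end{proposition}
\begin{proof}
Lattices fall into finitely many isomorphism classes. Each class is a countable union of orbits of $\widetilde R^*/R^*$, which has dimension $\delta_R$. This proves the first claim.

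Put $w=w(F)$ and $w_0=w(\widetilde R)$. Let $F_0\subset F$ be generated by $n$ general elements, so that $\widetilde RF_0=\widetilde RF$, and let $c(F)$ be its colength. Choose $F_1\subset F^\vee$ in the same way. Then $\sHom(F,\widetilde R)=\widetilde RF_0^\vee/\widetilde RF_1$ has the same dimension as $F_0^\vee/F_1$. Hence $c(F)+c(F^\vee)=\langle w,w_0\rangle$, and by duality we may assume that $c(F)\le\frac12\langle w,w_0\rangle$.

By Cramer's rule, the image $J$ of $\Lambda^nF$ is strictly larger than $\Lambda^nF_0$. If $L$ is free and admissible, the Quot scheme of $J^\vee$ therefore has tangent space of dimension $\dim L/J\le c(F)-1$ at $L^\vee$. So it suffices to show that $\langle w,w-w_0\rangle\ge2$ or $e(F)\ge\delta_R+2$.

Both $w$ and $w_0$ are dominant and lie in the root lattice. We know that $\langle w,\tilde\alpha\rangle\ge4$, that $|w_0|^2=2\delta_R$, and that $\langle w_0,\tilde\alpha\rangle$ is the multiplicity of $R$.

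In type $A$, the coordinates of $w_0$ are $0$ or $\pm1$, and some coordinate of $w$ has $|w_i|\ge2$. So $\langle w,w-w_0\rangle\ge\sum|w_i|(|w_i|-1)\ge2$.

In type $D$, $w_0=(2,1,\dots)$ and $w_1+w_2\ge4$. So $\langle w,w-w_0\rangle\ge w_1(w_1-2)+w_2(w_2-1)\ge2$.

In type $E$ we have $\delta_R\le4$, so we may assume that $|w|^2\le10$. Then $w=2\tilde\alpha+\beta$, where $\beta$ is zero or a root orthogonal to $\tilde\alpha$. The projection of $w_0$ to $\tilde\alpha^\perp$ has square length at most $7/2$, so the integer $\langle\beta,w_0\rangle$ is at most $|\beta|^2$. Thus $\langle w,w-w_0\rangle\ge8-6=2$.
\end{proof}

\section{The universal stack of singular principal bundles}\label{stack}

\subsection{The objects}

Let $X_S\to S$ be a family of curves over a smooth connected affine base, versal at the singular points of each fiber. Let $\Delta\subset S$ be the discriminant. In this section the genus $g$ is arbitrary. Let $\cC\to S$ be the stack of torsion-free sheaves $F$ of uniform rank $n$. We consider four more algebraic stacks over $S$.
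\begin{itemize}
\item $\cS'$ parametrizes triples $(F,L,\tau)$. Here $L$ is torsion-free of uniform rank one, $\chi(L)-\chi(\Oo)=\chi(F)-n\chi(\Oo)$, and $\tau:\Lambda^nF\to L$ is non-zero at all generic points.
\item $\cS_{\SL}$ parametrizes the pairs $(F,\tau)$ for which $(F,\Oo,\tau)$ is such a triple.
\item $\cS_{\Sp}$ parametrizes \emph{symplectic sheaves}, that is, pairs $(F,\phi)$ where $\phi:F\to F^\vee$ is an alternating isomorphism.
\item $\cS_{\SO}$ parametrizes triples $(F,\phi,\tau)$, where $\phi$ is a symmetric isomorphism and $\tau:\Lambda^nF\to\Oo$ satisfies $\tau^2=\det\phi$ on the smooth locus.
\end{itemize}
Over $S\setminus\Delta$ these are the stacks of principal bundles for $\GL_n$, $\SL_n$, $\Sp_n$ and $\SO_n$. We write $\cZ'$ and $\cZ_G$ for the normalized closures of these open substacks.

\begin{lemma}\label{triples}
The morphism $\cZ'\to\cC$ is projective over every affine chart. If $(F,L,\tau)$ comes from $\cZ'$, then $\tau$ is an isomorphism on the smooth locus, and $L$ is admissible at every singular point $p$. If $L_p$ is free and $F_p$ is not, then $b(F_p)\ge4$.
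\end{lemma}
\begin{proof}
Let $V\to\cZ'$ be a smooth chart. The zero scheme of $\tau$ in the smooth locus of $X_V/V$ is a relative Cartier divisor, so its image in $V$ is open. It is empty off $\Delta$ by the condition on $\chi$. Hence it is empty. Duals of flat families of torsion-free sheaves on Gorenstein curves are flat and commute with base change. All these sheaves have depth at least two at the singular points of the fibers of $X_V$. So morphisms between them, such as $\tau^{-1}:\Lambda^nF^\vee\to L^\vee$, extend from the smooth locus.

Let $U$ be an affine chart of $\cC$. For $m\gg0$, a general $j:F\to\Oo(m)^n$ is injective on all fibers over $U$. For a triple over $V\to U$, the map $\det j\circ\tau^{-1}$ identifies $L$ with $\mathscr I_D(nm)$, where $D$ is flat over $V$ and equals $\operatorname{div}(\det j)$ off $\Delta$. Conversely, such a $D$ defines a triple. So $U\times_\cC\cZ'$ is the normalized closure of the graph of a map from $U\setminus\Delta$ to the relative Hilbert scheme of points. This proves projectivity. The cycles of $D$ and of $\operatorname{coker}j$ agree off $\Delta$, hence everywhere. This gives the length condition in admissibility.

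For the last claim, smooth the triple over a discrete valuation ring. On the resulting normal surface germ, the extension of $L_p$ is the reflexive determinant of the extension of $F_p$. If the non-free part of $F_p$, or its syzygy, had rank one, then it would be isomorphic to $L_p$, or to $L_p^\vee$, which are free. So both ranks are at least two, and their sum is $b(F_p)$.
\end{proof}

\subsection{Local structure and dimensions}\label{local}

Consider an object of $\cC$, $\cS'$ or $\cS_G$ on a curve $X$, with $\tau$ invertible on the smooth locus. Let $\aut$ be its sheaf of infinitesimal automorphisms. On the smooth locus the object is a principal bundle, so its deformations there are locally trivial. Also $H^2(X,\aut)=0$. Hence restricting deformations to the completions at the singular points is formally smooth, and its kernel on relative tangent spaces is $H^1(X,\aut)$. This has two consequences.

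First, a complete local ring of a smooth chart is a power series ring over the completed tensor product of the local hulls. This description is compatible with discriminants, hence with our closures and normalizations. Since products of klt pairs are klt, the klt property can be checked one singular point at a time. It can be checked on any curve that carries the same local object.

Second, the objects of $\cC$, $\cS_\Sp$ or $\cS_\SO$ on $X$ with given local isomorphism types form a locus of dimension $-\chi(\aut)$. There are finitely many local types. The sheaf $\aut$ consists of all endomorphisms of $F$, of the symmetric forms on $F$, or of the alternating forms, respectively. Its dual is the subsheaf of those that locally factor through a free module. Writing $\underline\aut$ for the quotient, Serre duality gives
\begin{equation}\label{dim}
-\chi(\aut)=(g-1)\dim G-\tfrac12\dim\underline\aut,
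\end{equation}
where $G=\GL_n$ in the case of $\cC$.

\begin{proposition}\label{dimension}
The fibers of $\cZ_G\to S$ have dimension at most $(g-1)\dim G$. The locus where $F$ is not locally free has codimension at least two in $\cZ_G$ and in $\cZ'$. For $\SL_n$ and $\Sp_n$, it has codimension at least two in every fiber.
\end{proposition}
\begin{proof}
For $\SO_n$, the first claim follows from (\ref{dim}). For the second it remains to consider curves with one node, where $F_p=R^{n-s}\oplus\widetilde R^s$. The codimension in the fiber is $s(s-1)/2$, and Lemma \ref{triples} excludes $s=1$.

For $\Sp_n$, we need $\dim\underline\aut\ge3$ when some $F_p$ is not free. By Lemma \ref{selfdual}, self-dual summands of $F_p$ have even multiplicity, so $F_p$ has a summand $M\oplus M^\vee$ with $M\in I$. Thus $\underline\aut$ contains $\sHom(M,M)$, the stable symmetric forms on $M$, and those on $M^\vee$. If $M$ is self-dual, all three spaces are non-zero. Otherwise $M^\vee\simeq\Omega M$, so $M$ has uniform rank, and we are done unless $|w(M)|^2=2$. In that case $b(M)=2$ and $M$ has rank one. Then every element of the non-zero space $\sHom(M,M^\vee)$ is symmetric.

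For $\cZ'$, each point where $F$ is not free contributes at least $\mu+e(F_p)-\delta_R$ to the codimension, by (\ref{dim}) and Proposition \ref{lattices}. Except at a node we have $\mu>\delta_R$. So the contribution is at least two, unless $F_p=R^{n-1}\oplus\widetilde R$ at a node. In that case $L_p$ is unique, and the contribution is two.

For $\SL_n$, Lemma \ref{triples} and Proposition \ref{lattices} show that the triples on $X$ with $L\in\mathrm{Pic}^0X$ and $F$ not locally free form a stack of dimension at most $n^2(g-1)-2$. Tensoring with $\mathrm{Pic}^0X$ preserves this stack and permutes the $L$ transitively. The Picard stack has dimension $g-1$, so the fiber over $L=\Oo$ has dimension at most $(n^2-1)(g-1)-2$.
\end{proof}

Write $\lambda=\det R\Gamma$, and define a virtual sheaf by
$$\Xi=\begin{cases}n(F+F^\vee)-L-L^\vee-(n^2-2)\Oo&\text{on }\cZ',\\ (n\pm2)(F-n\Oo)+(\dim G)\Oo&\text{on }\cZ_\Sp\ (+)\text{ and }\cZ_\SO\ (-).\end{cases}$$
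Where $F$ is locally free, the stack is smooth over $S$, with relative canonical bundle $\lambda(\aut)$. There $\aut-\Xi$ is associated with a virtual representation whose character vanishes to order three at the identity. By Grothendieck--Riemann--Roch and Proposition \ref{dimension},
\begin{equation}\label{K}
K_{\cZ}\sim_{\mathbb Q}K_S+\lambda(\Xi).
\end{equation}
In particular $K_\cZ$ is $\mathbb Q$-Cartier. On a chart with a compatible action of $\Gm$, the same argument in equivariant Chow groups makes (\ref{K}) equivariant.

\subsection{A criterion for klt singularities}

The weight of a line bundle at a fixed point of $\Gm$ means the degree of a homogeneous local generator.

\begin{lemma}\label{criterion}
Let $\Gm$ act on a normal quasi-projective variety $Y$ that has a non-zero regular function of positive degree. Let $D$ be an invariant effective $\mathbb Q$-divisor with $K_Y+D$ $\mathbb Q$-Cartier. Suppose that the non-klt locus of $(Y,D)$ is complete, and that $K_Y+D$ has positive weight at each of its fixed points. Then this locus is empty.
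\end{lemma}
\begin{proof}
Take an equivariant projective log resolution $W$, with crepant boundary $D_W$. The union $N$ of the components of coefficient at least one is projective. Suppose that it is not empty. Embed it equivariantly in a projective space, and take a homogeneous coordinate of maximal degree among those that are non-zero on $N$. The corresponding affine open set of $N$ has only functions of non-positive degree. So it contains a fixed point at which the cotangent space of $N$ has non-positive weights.

Choose homogeneous coordinates $z_i$ on $W$ at this point, with $D_W=\sum d_i\operatorname{div}z_i$. By the assumption on $Y$, some $z_i$ has positive degree. If two components of $N$ passed through the point, $N$ and $W$ would have the same cotangent space there, which is impossible. So we may assume that $N=\{z_1=0\}$ locally, with $\deg z_1>0$ and $\deg z_i\le0$ for $i>1$. The weight of $K_W+D_W$ is then $\sum(1-d_i)\deg z_i\le0$, a contradiction.
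\end{proof}

\subsection{Singularities and flatness}

\begin{theorem}\label{klt}
The stacks $\cZ'$, $\cZ_\SL$ and $\cZ_\Sp$ are klt. If all the Coxeter numbers are at most $45$, then $\cZ_\SO$ is klt. If they are at most $7$, then $(\cZ_\SO,\frac12\Delta)$ is klt.
\end{theorem}
\begin{proof}
Forgetting a trivialization of $L$ is smooth on local deformation functors, so the case of $\cZ'$ implies that of $\cZ_\SL$. Let $(\cZ,\mathcal T)$ be $(\cZ',\cC)$, $(\cZ_\Sp,\cS_\Sp)$ or $(\cZ_\SO,\cS_\SO)$. Let $\varepsilon\in\{0,\frac12\}$ be the coefficient of $\Delta$. Suppose that the theorem fails. By \S\ref{local}, it fails for a local object over a single singularity $R$. Choose such an object with $\mu$ minimal, and then with $e(F)$ minimal.

\emph{Step 1: An equivariant model.} Let $B$ be the base of the graded miniversal deformation of $R$. It is an affine space whose coordinates have positive degrees, with sum $\mu(h+2)$. The discriminant has degree $2\mu h$. Close up the family in the weighted projective plane. We get an equivariant family of curves over $B$, smooth along infinity. Its fibers over $B\setminus0$ have smaller Milnor numbers, and Coxeter numbers at most $h$. From now on $S=B$.

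Grade $F$ as in Theorem \ref{series}. Two non-degenerate forms of the same sign on $F$ are isometric, since a self-adjoint automorphism has a self-adjoint square root. So for $\Sp_n$ and $\SO_n$ we may take $\phi$ homogeneous of degree zero. Then $\tau$ is homogeneous as well, because on each branch it is a square root of $\det\phi$.

After passing to a finite cover of $\Gm$, we have an equivariant $G$-bundle on each punctured branch. It extends equivariantly over the point at infinity, because a homomorphism from a finite subgroup of $\Gm$ to the connected group $G$ extends to a cocharacter. We obtain an equivariant object of $\mathcal T$ on the central curve. By \S\ref{local}, a non-klt point of $\cZ$ lies above it. (For $\cZ'$, admissibility of $L$ gives the condition on $\chi$.)

\emph{Step 2: A slice.} Bases of $H^0(F(m))$, for $m\gg0$, form a chart of $\mathcal T$ that is a $\GL_l$-torsor over its image. A homogeneous basis gives a fixed point $o$ for an action of $\Gm$ on this chart. Let $U$ be an invariant affine neighborhood of $o$, and put $U'=U\times_{\mathcal T}\cZ$. It is projective over $U$.

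The map from $T_oU$ to the tangent space of the local hull is surjective. As a virtual representation, its kernel is $\mathfrak{gl}_l-H^0(\aut)+H^1(\aut)$. Choose homogeneous functions $t_1,\dots,t_r$ vanishing at $o$ that give coordinates on this kernel. Then
$$r=l^2-\chi(\aut),\qquad\sum\deg t_i=\wt\lambda(\aut).$$
Let $U_0\subset U$ and $Y\subset U'$ be their zero schemes. The completion of $U_0$ at $o$ is the local hull. Formally along the fiber over $o$, the morphism $U'\to U$ is the product of $Y\to U_0$ with $\mathbb A^r$.

By the two minimality assumptions, the image in $U$ of the non-klt locus lies over $0\in B$ and has dimension at most $r$. For $\Sp_n$ and $\SO_n$ we read the second assumption as minimality of $\dim\underline\aut$, which equals $2e(F)$ in the case of $\cC$; the bound is then (\ref{dim}). Hence, after shrinking $U_0$ invariantly, $Y$ is normal, and its non-klt locus is non-empty and lies in the projective fiber over $o$. The discriminant is a function of positive degree on $Y$. By Lemma \ref{criterion}, it remains to show that $K_Y+\varepsilon\Delta$ has positive weight at every fixed point over $o$.

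\emph{Step 3: The weight.} By (\ref{K}) and adjunction, this weight is
$$\mu(h+2)-2\varepsilon\mu h-\wt\lambda(\aut-\Xi).$$
The character of the cohomology of an equivariant sheaf is the Hilbert series of its sections on the affine curve, minus the series of its polar parts at infinity. For $\aut-\Xi$ the latter is $O(u^2)$, since the characters of the fibers at infinity are $O(u^3)$. Writing $[u]$ for the coefficient of $u$, the weight is therefore
\begin{equation}\label{weight}
\mu(h+2)-2\varepsilon\mu h+[u](H_{\aut}-H_\Xi).
\end{equation}

For $\Sp_n$ and $\SO_n$, we have $H_\aut=\frac12(H_{\End F}\pm\mathrm{Tr}_F)$, and $P_F$ is even. Substituting the definitions of $\eta$ and $\kappa$ gives
$$[u](H_\aut-H_\Xi)=\tfrac12(\eta_1\pm\kappa_1).$$
For $\Sp_n$ this is non-negative by Theorem \ref{series}. For $\SO_n$ it is at least
$$\tfrac14|w(F)|^2-\tfrac12\langle w(F),\xi\rangle\ge-\tfrac14|\xi|^2 .$$
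By the table, $\frac14|\xi|^2<\mu(h+2)$ for $A_{\le44}$, $D_{\le23}$, $E_6$, $E_7$ and $E_8$. Likewise $\frac14|\xi|^2<2\mu$ for $A_{\le6}$ and $D_4$. So (\ref{weight}) is positive.

For $\cZ'$, the module $L$ at a fixed point is graded. Admissibility shows that $P_F$ and $P_L$ have the same linear coefficient. Hence
\begin{align*}
H_\aut-H_\Xi&=\eta(F,F)+H_R\big((P_F-n)(P_{F^\vee}-n)+P_L+P_{L^\vee}-2\big)\\
&=\eta(F,F)+H_R(P_LP_{L^\vee}-1)+O(u^3).
\end{align*}
Name the variables so that $f$ contains a pure power $y^s$, and let $a=\deg x$ and $c=\deg y$. Both $L$ and $R$ are free of rank $s$ over $\C[x]$. Let $\sigma_L$ and $\sigma_R$ be the variances of the degrees of their generators. Then $P_LP_{L^\vee}=1+(\sigma_L-\sigma_R)u^2+\cdots$ and $H_R=s/(au)+\cdots$. We have $\sigma_L\ge0$, $\sigma_R=c^2(s^2-1)/12$, $sc=2h$ and $\mu=(2h-a)(2h-c)/(ac)$. Since $\eta_1\ge0$ and $a,c\le h$,
$$[u](H_\aut-H_\Xi)\ge-\frac{s\,\sigma_R}{a}=-\mu\,\frac{h(2h+c)}{6(2h-a)}\ge-\frac{\mu h}2 .$$
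So (\ref{weight}) is positive in this case too.
\end{proof}

Over $S\setminus\Delta$, the morphism $\Bun_\Spin\to\Bun_\SO$ is a gerbe followed by a finite \'etale morphism. We define $\cZ_\Spin$ as the normalization of $\cZ_\SO$ in the latter.

\begin{corollary}\label{flat}
For $G=\SL_n,\Sp_n,\SO_n,\Spin_n$, under the bounds of the main theorem, $\cZ_G$ has rational singularities and is flat over $S$. For $\SL_n$ and $\Sp_n$, each fiber is normal and irreducible, and it contains $\Bun_G(X)$ with complement of codimension at least two. For $\Sp_n$ the fibers are klt.
\end{corollary}
\begin{proof}
A general point of a divisor of $\cZ_\SO$ over $\Delta$ is a bundle on a curve with one node. The monodromy around this divisor either fixes a given spin lift or changes it by the class of the vanishing cycle, according to the restriction of the lift to that cycle. The change does not affect this restriction. So $\cZ_\Spin\to\cZ_\SO$ has ramification indices at most two. The klt pair $(\cZ_\SO,\frac12\Delta)$ therefore pulls back to a klt pair with effective boundary.

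Thus $\cZ_G$ has rational singularities in all cases, and so it is Cohen--Macaulay. It is flat by Proposition \ref{dimension}. The same proposition and Serre's criterion give normality of the fibers for $\SL_n$ and $\Sp_n$. They are irreducible because $\Bun_G(X)$ is \cite[\S5]{BF}.

For the last claim, repeat the proof of Theorem \ref{klt} on the fiber over $0\in B$. The weight is now $\frac12(\eta_1+\kappa_1)\ge\frac12e(F)>0$. Since all arrows have degree one, stable morphisms between members of $I$ have non-negative degree. By AR duality, $\mathrm{Ext}^1(F,F)$ then lies in negative degrees. So the coordinates of the slice have positive degrees, and they provide the function required in Lemma \ref{criterion}.
\end{proof}

\section{A flat compactification of the universal moduli space}\label{main}

\subsection{Construction}

Let $S\to\cU$ be a smooth chart. Polarize the curves by a fixed very ample power of the dualizing sheaf. Let $\alpha$ be the multiplicity of a sheaf of uniform rank $n$, and put $\delta=3ng\alpha$.

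An object of $\cS_G$ defines a swamp $F^{\otimes a}\to\Oo$. This is $\tau$, with $a=n$, for $\SL_n$, and $\phi$, with $a=2$, for the other groups. We call the object \emph{semistable} if this swamp is $\delta$-semistable in the sense of \cite[\S2.4]{MC}.

We use the following result (\cite[\S3.3]{Lan}, \cite[\S2.5]{MC}). The $\delta$-semistable swamps with a given Hilbert polynomial have a moduli space that is projective over $S$. It is a GIT quotient, and its semistable locus parametrizes these swamps, up to scalars, with a basis of $H^0(F(k))$. The linearization is $\lambda(F(l))^{n_1}\otimes\mathscr N^{n_2}$. Here $l\gg k\gg0$, $n_1,n_2>0$, and $\mathscr N$ is the line bundle on the parameter space in which the universal swamp takes values.

\begin{theorem}\label{exist}
For $G=\SL_n,\Sp_n,\SO_n,\Spin_n$, the semistable locus $\cZ_G^{ss}$ has a good moduli space $\mathrm M_G$ relative to $\cU$. It is flat and projective over $\cU$, with Cohen--Macaulay fibers. A power of $\theta=\lambda(F)^{-1}$ descends to a relatively ample line bundle. The fiber over a smooth curve $X$ is $\mathrm M_X(G)$.
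\end{theorem}
\begin{proof}
Consider a $\delta$-semistable swamp of one of our symmetry types, of uniform rank $n$ and with $\chi(F)=n(1-g)$. We claim that its kernel $F'\subset F$ is zero. If not, semistability for $0\subset F'\subset F$ reads
$$\alpha\chi(F')-\alpha'\chi(F)+a\delta\alpha'\le0,$$
where $\alpha'$ is the multiplicity of $F'$. So $Q=F/F'$ has $\chi(Q)\ge\chi(F)+a\delta/\alpha>n(2g-2)$. For a bilinear form, $Q$ embeds in $Q^\vee$, and so $\chi(Q)\le0$. For $\SL_n$, the pullback of $Q$ to the normalization of its support, modulo torsion, has non-positive degree on each component. There are at most $2g-2$ components, so $\chi(Q)\le n(2g-2)$. This proves the claim. In the bilinear case $F\to F^\vee$ is then an isomorphism, as both sheaves have the same $\chi$.

It follows that $\cZ_G^{ss}$ is finite over a closed substack of the stack of $\delta$-semistable swamps. For $\SO_n$ we also use that $\tau$, being a square root of $\det\phi$, extends over any discrete valuation ring with smooth generic curve. Hence $\cZ^{ss}_G$ has a good moduli space, projective over $S$.

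On $\cZ_G^{ss}$, the GIT polarization becomes $\lambda(F(l))^{n_1}\otimes\lambda(F(k))^{-c}$, where $c\,\chi(F(k))=n_1\chi(F(l))+an_2$. In particular $c>n_1$. Since $\det F$ is trivial on the smooth locus, all the $\lambda(F(j))$ agree with $\theta^{-1}$ \'etale locally on $S$. So the polarization is a positive rational multiple of $\theta$.

The stack $\cZ^{ss}_G$ is compatible with smooth base change, so these spaces glue over $\cU$. Flatness passes to invariants. By Boutot's theorem $\mathrm M_G$ has rational singularities, so its fibers are Cohen--Macaulay.

Good moduli spaces commute with base change, so it remains to identify semistability on a smooth curve. For $\SL_n$, the term involving $\delta$ vanishes for every filtration. For a non-degenerate bilinear form that term never destabilizes, and it vanishes on the self-dual Harder--Narasimhan filtration with symmetric weights. So the swamp is semistable exactly when the vector bundle $F$ is. This is equivalent to Ramanathan's condition.
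\end{proof}

\subsection{The fibers for $\SL_n$ and $\Sp_n$}

\begin{theorem}\label{fibers}
Let $G=\SL_n$ or $\Sp_n$, and let $\mathrm M_X$ be the fiber of $\mathrm M_G$ over $X\in\cU_g$. For every $k\ge0$, the dimension of $H^0(\Bun_G(X),\theta^k)$ is the same as for a smooth curve. The fiber $\mathrm M_X$ is normal and irreducible, and it equals $\operatorname{Proj}\bigoplus_kH^0(\Bun_G(X),\theta^k)$. For $\Sp_n$ it is a klt Fano variety.
\end{theorem}
\begin{proof}
Normality and irreducibility follow from Corollary \ref{flat}. Work over $S$, write $\mathrm M=\mathrm M_G$, and let $\theta_k$ be the direct image of $\theta^k$ on $\mathrm M$. It is flat over $S$ and commutes with base change. Off $\Delta$ it is a line bundle, and there the relative anticanonical bundle is a positive power of $\theta_1$, up to a line bundle from the base \cite{DN,KN}.

The fibers of $\cZ_G^{ss}$ and of $\mathrm M$ are integral. Hence the vertical divisors of $\mathrm M$ come from $S$. Also, a subset of codimension two in $\mathrm M$ lying over $\Delta$ has preimage of codimension at least two. It follows that $\theta_k$ is the reflexive sheaf of a $\mathbb Q$-Cartier divisor, and that $-K_{\mathrm M}$ is $\mathbb Q$-Cartier and $\pi$-ample.

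A reductive quotient of a klt variety is of klt type \cite{BGLM}. So $\mathrm M$ is klt, and for $\Sp_n$ the fiber $\mathrm M_X$ is klt and Fano. Kawamata--Viehweg vanishing gives $R^i\pi_*\theta_k=0$ for $i>0$ and $k\ge0$. Therefore $\pi_*\theta_k$ is locally free, with fibers $H^0(\mathrm M_X,\theta_k)$.

By Corollary \ref{flat}, this last space equals $H^0(\Bun_G(X)^{ss},\theta^k)$. Any of its elements lifts to the semistable bundles on $X_S/S$. The unstable locus has codimension at least two on smooth curves, and at least one on all curves. So it has codimension at least two in the smooth stack $\Bun_G(X_S/S)$, and the lift extends over it. Thus $H^0(\mathrm M_X,\theta_k)=H^0(\Bun_G(X),\theta^k)$.
\end{proof}

\subsection{The moduli spaces of all sheaves}

So far we have worked with normalized closures. We now treat the stacks $\cC$ and $\cS_\Sp$ themselves.

\'Etale locally on $S$, choose disjoint sections $q_1,\dots,q_m$ of the smooth locus that meet all components of all fibers. Choose formal coordinates $z_j$ along them. Let $\mathscr A$ be the ring of functions on their complement. Let $\fg$ be $\mathfrak{sl}_r$ or $\mathfrak{sp}_{2r}$. For an $m$-tuple $\nu$ of dominant weights of level at most $k$, let $\mathscr H_\nu$ be the tensor product of the corresponding integrable modules of level $k$. Put
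$$\mathscr V_\nu=(\mathscr H_\nu\otimes\Oo_S)_{\fg\otimes\mathscr A}.$$
This module commutes with base change, is coherent, and satisfies propagation of vacua. The usual proofs \cite{Loo} use only that the curve is smooth along the sections and that their complement is affine.

For $\nu=0$, the dual of the fiber $\mathscr V_0(X)$ is $H^0(\Bun(X),\theta^k)$, where $\Bun$ refers to $\SL_r$ or $\Sp_{2r}$. This is stated in \cite[\S6]{BF} for stable curves. Its two inputs, uniformization and the integrality of the group of maps from the affine curve, are proved in \cite[\S5]{BF} for all reduced curves.

\begin{lemma}\label{blocks}
Every $\mathscr V_\nu$ is locally free.
\end{lemma}
\begin{proof}
Let $d_\nu$ be the generic rank and $X$ a fiber, so that $\dim\mathscr V_\nu(X)\ge d_\nu$. Glue two copies of $X$ at the points $q_j$. This gives a curve $X'$ with simple singularities and ample dualizing sheaf. Mark a new smooth point on each component of $X'$, and place the vacuum module there.

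By propagation of vacua, an element $\psi_\nu$ of $\mathscr V_\nu(X)^*\otimes\mathscr V_{\nu^*}(X)^*$ defines a map from $\mathscr H_\nu\otimes\mathscr H_{\nu^*}$ to the dual of the product of the vacuum modules. Evaluating on the canonical invariant vector $v_\nu$ of lowest energy gives
$$\bigoplus_\nu\mathscr V_\nu(X)^*\otimes\mathscr V_{\nu^*}(X)^*\longrightarrow\mathscr V_0(X')^*.$$
This map is injective. Indeed, the kernel of $\sum\psi_\nu$ is a submodule for the $2m$ affine Lie algebras, because functions with poles at the $q_j$ and at the new points approximate arbitrary Laurent series at the $q_j$. And $\sum v_\nu$ generates the direct sum of the pairwise distinct irreducible modules $\mathscr H_\nu\otimes\mathscr H_{\nu^*}$.

The Chevalley involution gives $\mathscr V_\nu\simeq\mathscr V_{\nu^*}$. By Theorem \ref{fibers} for $X'$, and the factorization rule for the Verlinde numbers, $\dim\mathscr V_0(X')=\sum d_\nu^2$. Hence $\sum(\dim\mathscr V_\nu(X))^2\le\sum d_\nu^2$. So all the fiber dimensions are constant, and $S$ is reduced.
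\end{proof}

\begin{theorem}\label{modular}
The stacks $\cC$ and $\cS_\Sp$ are flat over $\cU_g$, and $\cS_\Sp=\cZ_\Sp$. Thus $\mathrm M_{\Sp_n}$ is the moduli space of all semistable symplectic sheaves. Simpson's projective moduli space $\mathrm M_{\GL_n}$ of semistable sheaves of uniform rank $n$ and given degree \cite{Sim} is flat over $\cU_g$.
\end{theorem}
\begin{proof}
Let $\mathscr K=\bigoplus_j\C((z_j))^n$. Let $\mathrm{Gr}$ be its Sato Grassmannian. In the symplectic case, let it be the Lagrangian one for the form $\sum_j\operatorname{Res}\langle\,,\rangle dz_j$. By the Krichever correspondence, the closed subscheme
$$\mathscr Y=\{W:\mathscr AW\subset W\}\subset\mathrm{Gr}\times S$$
parametrizes torsion-free sheaves, respectively symplectic sheaves with values in the dualizing sheaf, together with formal trivializations along the $q_j$. It is faithfully flat over the stack of these sheaves. Twisting the form by a line bundle does not change the local objects or their hulls. So it suffices to prove that $\mathscr Y$ is flat over $S$.

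Let $\Phi$ be the semi-infinite exterior power of $\mathscr K$. It is the space of Pl\"ucker coordinates, and it is the union of the exterior algebras of the spaces $\bigoplus_j(z_j^{-s}\C[[z_j]]/z_j^s\C[[z_j]])^n$. Let $\Pi=\bigoplus\Pi_r$ be the Pl\"ucker ring of $\mathrm{Gr}$. For $r\ge2$, the Fock space $\Phi^{\otimes r}$ carries an action of the affine Lie algebras of $\fg=\mathfrak{sl}_r$, respectively of $\fg=\mathfrak{sp}_{2r}\supset\mathfrak{sl}_r$. It is a direct sum of modules $\mathscr H_\nu$ \cite{Has}.

By skew Howe duality \cite{How}, multiplication of Pl\"ucker coordinates induces an isomorphism
$$(\Phi^{\otimes r})_\fg\simeq\Pi_r .$$
Indeed, for a finite-dimensional space $E$, the $\fg$-coinvariants of $(\Lambda E)^{\otimes r}$ are the sum of the $r$-th Cartan powers of the $\Lambda^dE$. In the symplectic case they are the $r$-th Cartan power of the last fundamental representation of $\Sp(E)$. Now pass to the union.

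The conjugates of $E_{11}-E_{22}\in\mathfrak{sl}_r$ span $\fg$. So, for $a\in\mathscr A$, the image of $(\fg\otimes a)\Phi^{\otimes r}$ in $\Pi_r\otimes\Oo_S$ is spanned by the elements
$$\big((av_1)v_2-v_1(av_2)\big)v_3\cdots v_r,\qquad v_i\in\Phi .$$
Here $a$ acts on $\Phi$ up to an additive scalar, which cancels. The quadrics in parentheses say that the Pl\"ucker vector of $W$ is an eigenvector of $a$. They define the zero scheme of the vector field of $a$, which is the scheme $\{aW\subset W\}$.

Therefore $\mathscr Y$ is the Proj of a graded algebra whose part of degree $r\ge2$ is $(\Phi^{\otimes r}\otimes\Oo_S)_{\fg\otimes\mathscr A}$. This is a direct sum of modules $\mathscr V_\nu$, so it is flat by Lemma \ref{blocks}. Hence $\mathscr Y$, $\cC$ and $\cS_\Sp$ are flat, and so is the good moduli space $\mathrm M_{\GL_n}$.

By flatness, the bundles on smooth curves are dense in $\cS_\Sp$. It remains to see that $\cS_\Sp$ is normal. Over points of codimension at least two in $S$, it has depth at least two, again by flatness. Off $\Delta$ it is smooth. At a node, its fiber is locally modeled on the scheme $\{PP^*=P^*P=0\}$ of linear maps between two symplectic spaces of equal dimension \cite{Fal}, and this scheme is reduced \cite{DC}. Serre's criterion now gives normality.
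\end{proof}

This completes the proof of the main theorem. The bounds $45$ and $7$ mark where our estimate for (\ref{weight}) stops being positive, and we do not know whether $\cZ_\SO$ and $\cZ_\Spin$ remain flat beyond them. We have not treated the exceptional groups. The anomaly found for $E_8$ in \cite{GG} suggests that (c) should not be expected for all of them.

\end{document}
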